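\documentclass[reqno,tbtags,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mod}{\mathop{\mathrm{Mod}}\nolimits}
\newcommand{\Hom}{\mathop{\mathrm{Hom}}\nolimits}
\newcommand{\Res}{\mathop{\mathrm{Res}}\nolimits}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
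\numberwithin{equation}{section}

\title[The exact range of algebraicity]{Theta characteristics and the exact range of algebraicity for homology of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaifullin proved that the rational homology group $H_k(\I_g;\Q)$ of the Torelli group is an algebraic representation of $\Sp_{2g}(\Z)$ for $k\le g-2$. We prove that this range is optimal in every genus $g\ge 3$. The group $H_{g-1}(\I_g;\Q)$ surjects onto an explicit irreducible representation that is not algebraic. It is the tensor product of a fundamental representation with the representation of $\Sp_{2g}(\F_2)$ on the even theta characteristics. In particular, symplectic transvections do not act unipotently in degree $g-1$. The new cohomology classes come from a secondary Euler class attached to a pair of spin structures. As an application, we find the first degree in which the cohomology of level subgroups of the mapping class group with algebraic coefficients depends on the level.
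\end{abstract}

\maketitle

\section{Introduction}

\subsection{Algebraicity of homology}
Let $\Mod_{g,p}^b$ be the mapping class group of an oriented genus $g$ surface with $p$ punctures and $b$ boundary components, where $b+p\le 1$ and zero indices are omitted. Let $H\cong\Z^{2g}$ be the first homology group of the surface. The \textit{Torelli group} $\I_{g,p}^b$ is the kernel of the surjection of $\Mod_{g,p}^b$ onto $\Gamma=\Sp(H)=\Sp_{2g}(\Z)$. Thus $\Gamma$ acts on the homology of $\I_{g,p}^b$. A finite-dimensional representation of $\Gamma$ over $\Q$ is \textit{algebraic} if it extends to a representation of the algebraic group $\mathbf{Sp}_{2g}$. The transvections $t_x\colon y\mapsto y+(x,y)x$ act unipotently on every such representation.

Algebraicity of the first rational homology for $g\ge 3$ goes back to Johnson~\cite{Joh85}, and that of the second for $g\ge 6$ is due to Minahan and Putman~\cite{MiPu25}. The general result is recent.

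\begin{theorem}[Gaifullin~\cite{Gai26a}]\label{thm_Gai}
Suppose that $k\le g-2$ and $b+p\le 1$. Then $H_k(\I_{g,p}^b;\Z)$ is finitely generated and is annihilated by $(t_x-1)^{k+1}$ for all $x\in H$, and $H_k(\I_{g,p}^b;\Q)$ is an algebraic representation of\/~$\Gamma$.
\end{theorem}

The bound $g-2$ enters the proof as the connectivity of an auxiliary complex, and it was not known whether anything happens to the group itself at this point. The groups $H_k(\I_g;\Z)$ are known not to be finitely generated only for $2g-3\le k\le 3g-5$, see~\cite{Mes92}, \cite{BBM10}, \cite{Gai24}. For finite generation the bound $g-2$ is in fact not optimal: Gaifullin~\cite{Gai26b} has shown that $H_2(\I_3;\Z)$ is finitely generated. In the same paper he asks whether $H_2(\I_3;\Q)$ is algebraic. We show that the other two conclusions of Theorem~\ref{thm_Gai} fail in the very next degree, in every genus.

\begin{thm}\label{thm_main}
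Suppose that $g\ge 3$ and $b+p\le 1$. Then $H_{g-1}(\I_{g,p}^b;\Q)$ is not an algebraic representation of\/ $\Gamma$. Moreover, if $x\in H$ is primitive, then no power of $t_x-1$ annihilates $H_{g-1}(\I_{g,p}^b;\Z)$.
\end{thm}

Hence $g-2$ is exactly the largest $n$ such that $H_k(\I_{g,p}^b;\Q)$ is algebraic for all $k\le n$.

\begin{remark}
The finite generation problem is not solved here. We do not decide whether $H_k(\I_g;\Z)$ is finitely generated for $g\ge 4$ and $g-1\le k\le 2g-4$. Nor do we decide algebraicity in the degrees $g\le k\le 2g-4$.
\end{remark}

\subsection{An explicit representation}
Let $\CQ$ be the set of quadratic refinements of the intersection form on $H/2H$ with Arf invariant zero. These are the even spin structures, or even theta characteristics~\cite{Joh80}. The group $\Gamma$ acts on $\CQ$ through $\Sp_{2g}(\F_2)$, and the action is doubly transitive~\cite[Sect.~7.7]{DiMo96}. So the space $\bS\subset\Q[\CQ]$ of formal linear combinations with coefficient sum zero is an absolutely irreducible representation of dimension $2^{g-1}(2^g+1)-1$.

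Let $\bV_{1^m}$ be the primitive part of $\Lambda^m(H\otimes\Q)$, that is, the $m$th fundamental representation. Put
$$
\bV=\begin{cases}\bV_{1^g}&\text{if $g$ is odd,}\\ \bV_{1^{g-2}}&\text{if $g$ is even.}\end{cases}
$$

\begin{thm}\label{thm_rep}
Suppose that $g\ge 3$ and $b+p\le 1$. Then $H^{g-1}(\I_{g,p}^b;\Q)$ contains a subrepresentation isomorphic to $\bS\otimes\bV$. Equivalently, there is a $\Gamma$-equivariant surjection
$$
H_{g-1}(\I_{g,p}^b;\Q)\twoheadrightarrow\bS\otimes\bV .
$$
\end{thm}

The dimension of $\bS\otimes\bV$ grows like $16^g$, up to a power of $g$. For $g=3$ it is $35\cdot 14=490$.

\subsection{Level subgroups}
Let $\Mod_g^1[\ell]$ be the kernel of the action of $\Mod_g^1$ on $H/\ell H$. Putman~\cite{Put22} proved that its cohomology in degree $k$ with algebraic coefficients agrees with that of $\Mod_g^1$ once $g$ is large compared with $k$. We obtain the exact range in which this holds for all levels and all coefficients.

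\begin{thm}\label{thm_level}
Suppose that $g\ge 3$. The restriction map
$$
H^k(\Mod_g^1;V)\to H^k(\Mod_g^1[\ell];V)
$$
is an isomorphism for all $\ell$ and all algebraic representations $V$ if $k\le g-2$. It is not surjective for $k=g-1$, $\ell=2$, and $V=\bV$.
\end{thm}

The first assertion is a direct consequence of Theorem~\ref{thm_Gai} and Borel's stability theorem. The second one is new.

\subsection{Outline of the proof of Theorem~\ref{thm_rep}}
Let $L$ be a line bundle of degree $g-1$ on a curve $C$, and let $Z$ be an effective divisor of degree $g$. The cohomology of $L$ is computed by a linear map $\rho\colon F\to G$ between two $g$-dimensional spaces, and $\rho$ degenerates when $L$ has a section. If $L$ is a theta characteristic, then $\rho$ can be replaced by a real linear map that never degenerates. This uses the quadratic space from Mumford's proof that the parity of a theta characteristic is a deformation invariant~\cite{Mum71}. It also uses the fact that a maximal isotropic subspace projects isomorphically onto a real form, which underlies the Euler class of Edidin and Graham~\cite{EdGr95}; see also~\cite{OhTh23}.

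So the Euler classes of $F$ and $G$ are equal for one reason for each even theta characteristic. Two such reasons differ by a class of degree $2g-1$. We multiply it by $g$ Abel--Jacobi classes and integrate over $Z$. The result is a class of degree $g-1$ on Torelli space.

To see that this class is nonzero, we evaluate it on a $(g-1)$-dimensional torus of curves that are close to a chain of elliptic curves. Church and Farb~\cite{ChFa12} evaluated Abel--Jacobi classes on tori of bounding pair maps. Our torus has one further factor, a separating Dehn twist, which is detected by the winding number of a theta constant.

\begin{remark}
The following picture motivated the construction but is not used in the proofs. For $g=3$ the Johnson class vanishes on the hyperelliptic locus, which is where the even theta constants vanish. So its product with the logarithmic derivative of an even theta constant has no residue. In higher genus, a curve with a vanishing even theta constant carries a pencil of degree $g-1$. By Colombo and van Geemen~\cite{CoGe93}, such a pencil forces a relation on the cycle of the curve in its Jacobian. The secondary Euler class is a topological version of the product of this relation with a logarithmic derivative.
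\end{remark}

\subsection{Structure of the paper}
Section~\ref{section_prelim} recalls the necessary facts about Torelli space. The cohomology classes are constructed in Section~\ref{section_class} and the torus in Section~\ref{section_torus}. Section~\ref{section_integrals} contains a computation with tautological classes. Theorems~\ref{thm_main} and~\ref{thm_rep} are proved in Section~\ref{section_proof}, and Theorem~\ref{thm_level} in Section~\ref{section_level}.

\subsection{Conventions and notation}
From now on $g\ge 3$, and (co)homology has rational coefficients unless stated otherwise. We fix a symplectic basis $a_1,b_1,\ldots,a_g,b_g$ of $H$, and denote by $a_1^*,b_1^*,\ldots,a_g^*,b_g^*$ the dual basis of $H^*=\Hom(H,\Q)$. All representations $\bS$ and $\bV_{1^m}$ are self-dual. A sign written as $\pm$ depends only on $g$ and on orientation conventions.

\section{Torelli space and its Picard bundle}\label{section_prelim}

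Let $\CT$ be the moduli space of smooth genus $g$ curves $C$ equipped with a point $o\in C$, a nonzero tangent vector at $o$, and a symplectic isomorphism $H_1(C;\Z)\cong H$. It is a connected complex manifold and a $K(\I_g^1,1)$. The group $\Gamma$ acts on it freely, and $\CT/\Gamma$ is a $K(\Mod_g^1,1)$.

Let $\pi\colon\CC\to\CT$ be the universal curve, with its section $o$. We write $K$ both for the relative canonical bundle and for its first Chern class. The given tangent vector trivializes $K$ along $o$. For $v\in H^*$, there is a unique class $\nu(v)\in H^1(\CC)$ that restricts to $v$ on the fibres and to zero on the section. This follows from the Leray spectral sequence of the pair $(\CC,o)$.

Let $\CJ\to\CT$ be the relative Picard variety of line bundles of degree $g-1$. We normalize the universal line bundle $L$ on $\CC\times_{\CT}\CJ$ by trivializing it along $o$. Then it has no automorphisms, so $\Gamma$ acts on it. Each point of $\CT$ has a period matrix $\tau$ and a Riemann theta characteristic $\kappa_0$. Sending $(\alpha,\beta)\in\R^g\times\R^g$ to $\kappa_0+\tau\alpha+\beta$ gives a diffeomorphism
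$$
\CT\times\T\cong\CJ,\qquad \T=\R^{2g}/\Z^{2g}.
$$
We use the following classical facts, see~\cite[Chs.~I, IV and App.~B]{ACGH85}, \cite{Fay73}, \cite{Joh80}.

\begin{enumerate}
\item The group $\Gamma$ acts on $\CT\times\T$ diagonally, and its action on $\T$ is affine.
\item Theta characteristics correspond to the half-integer points of $\T$. The even ones are those with $4\,\alpha\cdot\beta$ even. They form a $\Gamma$-invariant subset, which we identify with $\CQ$. An even theta characteristic on a general curve has no nonzero sections.
\item The line bundles with a nonzero section form a divisor $\Theta\subset\CJ$. Locally, the theta function $\theta[\alpha,\beta](0,\tau)$ is a nowhere vanishing smooth multiple of an equation of $\Theta$. The determinant of the map
$$
H^0\bigl(C,L(go)\bigr)\to H^0\bigl(C,L(go)/L\bigr)
$$
is also a local equation of $\Theta$.
\end{enumerate}

Over $\CT\times\CQ$, the line bundles $L^2$ and $K$ are isomorphic on each fibre, and both are trivialized along $o$. So they are canonically isomorphic.

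The map $\mu\colon L\mapsto L^3\otimes K^{-1}$ is a $\Gamma$-equivariant self-map of $\T$. It fixes $\CQ$ pointwise and acts on $H_j(\T)$ as multiplication by $3^j$. Its eigenspaces split the exact sequence
$$
0\longrightarrow H_1(\T)\longrightarrow H_1(\T,\CQ)\stackrel{\partial}{\longrightarrow}\bS\longrightarrow 0.
$$
Thus we have a $\Gamma$-invariant decomposition
\begin{equation}\label{eq_split}
H_1(\T,\CQ)=H_1(\T)\oplus\bS .
\end{equation}

\section{A secondary Euler class}\label{section_class}

Let $X=\CC\times_{\CT}\cdots\times_{\CT}\CC$ be the $g$-fold fibre product, and put
$$
Y=X\times\T,\qquad Y_0=X\times\CQ .
$$
A point of $Y$ consists of a point $C$ of $\CT$, points $z_1,\ldots,z_g\in C$, and a line bundle $L$ of degree $g-1$. Put $Z=z_1+\cdots+z_g$ and
$$
F=H^0\bigl(C,L(Z)\bigr),\qquad G=H^0\bigl(C,L(Z)/L\bigr).
$$
Since $L(Z)$ has degree $2g-1$, these spaces form complex vector bundles of rank $g$ on $Y$. The natural map $\rho\colon F\to G$ has kernel $H^0(C,L)$.

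\begin{propos}\label{propos_phi}
There is an orientation-preserving isomorphism of real vector bundles $\varphi\colon F|_{Y_0}\to G|_{Y_0}$ with the following properties.
\begin{enumerate}
\item Its homotopy class is invariant under\/ $\Gamma$ and under permutations of $z_1,\ldots,z_g$.
\item Over the open subset of\/ $Y_0$ where $H^0(C,L)=0$, it is homotopic to $\rho$ through isomorphisms.
\end{enumerate}
\end{propos}

\begin{proof}
Over $Y_0$ we have $L^2=K$. Following Mumford~\cite{Mum71}, consider the bundles
$$
W=H^0\bigl(C,L(Z)/L(-Z)\bigr),\qquad E=H^0\bigl(C,L/L(-Z)\bigr)\subset W
$$
of ranks $2g$ and $g$. The form $\langle s,s'\rangle=\sum_{z\in Z}\Res_z(ss')$ on $W$ is symmetric and nondegenerate, and $E$ is isotropic. The bundle $F$ embeds in $W$, because $L(-Z)$ has degree $-1$. It is isotropic by the residue theorem. We have $W/E=G$, and $\rho$ is the composite $F\to W\to W/E$.

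Choose a real subbundle $W^+\subset W$ of rank $2g$ on which the form is real and positive definite. Then $W=W^+\oplus iW^+$. In each fibre the possible choices form the contractible space $\mathrm{O}_{2g}(\C)/\mathrm{O}_{2g}(\R)$. So $W^+$ exists and is unique up to homotopy. Define $\varphi$ as the composite
$$
F\longrightarrow W^+\longrightarrow W/E=G,
$$
where the first map is twice the projection along $iW^+$. An isotropic subspace meets both $W^+$ and $iW^+$ trivially. Hence both maps are injective, and so they are isomorphisms. Property~(1) follows from the uniqueness of $W^+$ up to homotopy.

Where $H^0(C,L)=0$, we have $W=F\oplus E$, and the form identifies $E$ with the dual of $F$. A Hermitian metric $h$ on $F$ then gives an antilinear isomorphism $\sigma\colon F\to E$ with $\langle f',\sigma f\rangle=h(f',f)$. We may take $W^+=\{f+\sigma f\}$. Since $f-\sigma f\in iW^+$, for this choice $\varphi(f)$ is the class of $f+\sigma f$ modulo $E$, which is $\rho(f)$. This proves~(2).

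Finally, each component $X\times\{q\}$ of $Y_0$ is connected and contains a point at which $H^0(C,L)=0$. At that point $\varphi$ is homotopic to a complex linear map. So $\varphi$ preserves orientation everywhere.
\end{proof}

Let $\widehat Y$ be the union of two copies of $Y$ glued along $Y_0$. Gluing $F$ on the first copy to $G$ on the second by means of $\varphi$, we get an oriented real vector bundle $\widehat F$ of rank $2g$ on $\widehat Y$. Let $\widehat G$ be the pullback of $G$ under the folding map $\widehat Y\to Y$. The difference of Euler classes $e(\widehat F)-e(\widehat G)$ vanishes on the second copy of $Y$, which is a retract of $\widehat Y$. It therefore defines a class
$$
d\in H^{2g}(\widehat Y,Y)=H^{2g}(X\times\T,X\times\CQ).
$$
By Proposition~\ref{propos_phi}(1), the class $d$ is invariant under $\Gamma$ and under permutations of the points $z_j$.

For $c\in H_1(\T,\CQ)$, the slant product $d/c$ lies in $H^{2g-1}(X)$. Let $\nu_j(v)\in H^1(X)$ be the pullback of $\nu(v)$ from the $j$th factor, and let $\Pi_!$ denote integration along the fibres $C^g$ of $X\to\CT$. We set
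\begin{equation}\label{eq_Psi}
\Psi(c,v_1\wedge\cdots\wedge v_g)=\Pi_!\bigl((d/c)\,\nu_1(v_1)\cdots\nu_g(v_g)\bigr).
\end{equation}
The right-hand side has degree $(2g-1)+g-2g=g-1$. It is skew-symmetric in the $v_j$, because $d$ is symmetric and the classes $\nu_j(v_j)$ have odd degree. Thus we have constructed a $\Gamma$-equivariant map
$$
\Psi\colon H_1(\T,\CQ)\otimes\Lambda^gH^*\longrightarrow H^{g-1}(\CT)=H^{g-1}(\I_g^1).
$$

\section{A torus in Torelli space}\label{section_torus}

Let $A_1,\ldots,A_g$ be copies of the elliptic curve $\C/(\Z+i\Z)$. We identify $\bigoplus_j H_1(A_j;\Z)$ with $H$ so that $a_j$ and $b_j$ are the periods $1$ and $i$ of $A_j$. Put $w_1=1/2\in A_1$. For $2\le j\le g-1$, let $w_j$ vary in the annulus
$$
U_j=\bigl\{w\in A_j: |\mathop{\mathrm{Re}}w-1/2|<1/8\bigr\}.
$$
For $1\le j\le g-1$, glue $w_j\in A_j$ to $0\in A_{j+1}$, and call the resulting node $n_j$. We obtain a chain of elliptic curves. We mark the point $o=0\in A_1$ and the tangent vector $\partial/\partial z$ at it.

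Smooth the node $n_j$ by the plumbing $(z-w_j)z'=t_j$, where $z$ and $z'$ are the standard coordinates on $A_j$ and $A_{j+1}$. This gives a proper holomorphic family $\pi\colon\overline{\CC}\to S$ with smooth total space over
$$
S=U_2\times\cdots\times U_{g-1}\times\{|t_1|,\ldots,|t_{g-1}|<\delta\}.
$$
All nodes are separating. So the first homology of every fibre is identified with $H$, and the period matrix $\tau$ is holomorphic on the whole of $S$. It is block diagonal with blocks of sizes $j$ and $g-j$ when $t_j=0$.

Let $B_0$ be the $(g-2)$-torus given by $\mathop{\mathrm{Re}}w_j=1/2$. For small $\varepsilon>0$, put
$$
B=B_0\times\{t_1=\cdots=t_{g-2}=\varepsilon,\ |t_{g-1}|=\varepsilon\}=B_0\times S^1_t .
$$
The curves over $B$ are smooth, so we have a map $B\to\CT$. We use the same letters for classes on $\CT$ and their pullbacks to $B$.

Let $q,q'\in\CQ$ be the characteristics given by
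$$
q\colon\ \alpha=\beta=0,\qquad\qquad q'\colon\ \alpha=\beta=\bigl(0,\ldots,0,\tfrac12,\tfrac12\bigr).
$$

\begin{lem}\label{lem_theta}
If $\varepsilon$ is small, then the theta constants $\theta[q]$ and $\theta[q']$ have no zeros on $B$. Their winding numbers along the circle $S^1_t$ are $0$ and\/ $1$, respectively.
\end{lem}

\begin{proof}
When all $t_j=0$, the function $\theta[q]$ is a product of even genus one theta constants, so it is nonzero. By compactness it is nonzero on the set $B_0\times\{|t_j|\le\varepsilon\}$. The circle $S^1_t$ bounds a disc in this set, which gives the assertion for $q$.

The function $\theta[q']$ vanishes when $t_{g-1}=0$, since it then has the odd theta constant of $A_g$ as a factor. So $\theta[q']=t_{g-1}u$ with $u$ holomorphic on $S$. It suffices to show that $u\ne0$ when all $t_j=0$. At such a point
$$
u=\sum_{j\le k}\frac{\partial\theta[q']}{\partial\tau_{jk}}\,\frac{\partial\tau_{jk}}{\partial t_{g-1}}.
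$$
By the heat equation, $\partial\theta[q']/\partial\tau_{jk}$ is a nonzero multiple of the derivative $\partial^2/\partial z_j\partial z_k$ at $z=0$ of a product of $g$ genus one theta functions. The last two factors are odd and have simple zeros at the origin, and the others do not vanish there. So this derivative is nonzero exactly when $(j,k)=(g-1,g)$.

On the slice $t_1=\cdots=t_{g-2}=0$, the entry $\tau_{g-1,g}$ is the off-diagonal period of the genus two curve plumbed from $A_{g-1}$ and $A_g$. By the variational formula for a separating node (\cite[Ch.~III]{Fay73}, \cite{Yam80}), its derivative at $t_{g-1}=0$ is a nonzero constant times the product of the values of the two normalized differentials at the node. This product is nonzero.
\end{proof}

We fix such an $\varepsilon$.

\section{Tautological integrals}\label{section_integrals}

Let $G_q$ be the restriction of $G$ to $X=X\times\{q\}$. For $1\le i\le g$, define
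$$
r_i(v_1\wedge\cdots\wedge v_g)=\Pi_!\bigl(c_{g-i}(G_q)\,\nu_1(v_1)\cdots\nu_g(v_g)\bigr)\in H^{g-2i}(\CT).
$$
We evaluate these classes on $B$ for one vector. For $e\in\{1,g\}$, put
$$
v^{(e)}=a_e^*\wedge b_2^*\wedge\cdots\wedge b_{g-1}^*\wedge b_e^*,
$$
and set
\begin{equation}\label{eq_v}
v=v^{(1)}+(-1)^g v^{(g)}\in\Lambda^gH^* .
\end{equation}
Let $s_j\in H^1(B_0)$ be the pullback of $b_j^*$ under the map $w_j\colon B_0\to A_j$. The product $s_2\cdots s_{g-1}$ generates $H^{g-2}(B_0;\Z)$.

\begin{propos}\label{propos_taut}
On $B$ we have $r_1(v)=\pm2\,s_2\cdots s_{g-1}$, and $r_i(v)=0$ for $i\ge 2$.
\end{propos}

We first express the classes $r_i$ through integrals over a single copy of the curve. Let $\lambda_1,\ldots,\lambda_g$ be formal variables of odd degree. For $v_1,\ldots,v_g\in H^*$, put
$$
N=\lambda_1\nu(v_1)+\cdots+\lambda_g\nu(v_g).
$$
The summands commute with each other and have square zero.

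\begin{lem}\label{lem_gen}
Up to a sign depending only on $g$ and $i$, the class $r_i(v_1\wedge\cdots\wedge v_g)$ is the coefficient of $\lambda_1\cdots\lambda_g$ in
\begin{equation}\label{eq_gen}
\frac1{i!}\bigl(\pi_!\log(1+N)\bigr)^i\,\exp\Bigl(\tfrac12\pi_!\bigl(K\log(1+N)\bigr)\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The bundle $G_q=W/E$ is dual to $E$, so we may replace $c_{g-i}(G_q)$ by $c_{g-i}(E)$. The bundle $E$ has a filtration whose quotients are the fibres of $L(-z_1-\cdots-z_{j-1})$ at $z_j$. Hence
$$
c(E)=\prod_{j=1}^g\Bigl(1+\tfrac12K_j-\sum_{k<j}\Delta_{kj}\Bigr),
$$
where $K_j$ is the pullback of $K$ from the $j$th factor and $\Delta_{kj}$ is the class of the divisor $z_k=z_j$.

Expand the product by choosing, for each $j$, either $1+\frac12K_j$ or one of the classes $-\Delta_{kj}$. Such choices correspond to forests on $\{1,\ldots,g\}$ in which the labels increase away from the roots. There are $(|I|-1)!$ increasing trees on a set $I$. For each of them the divisors meet transversally in the diagonal $\Delta_I$, on which all $z_j$ with $j\in I$ coincide. Therefore
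$$
c(E)=\sum_{P}\prod_{I\in P}(-1)^{|I|-1}(|I|-1)!\;\Delta_I\,\bigl(1+\tfrac12K_{\min I}\bigr),
$$
where $P$ runs over the partitions of $\{1,\ldots,g\}$. A term belongs to $c_{g-i}(E)$ when the summand $1$ is taken in exactly $i$ blocks.

Now multiply by $\prod_j\lambda_j\nu_j(v_j)$ and apply $\Pi_!$. The result factors over the blocks. The block $I$ contributes the image under $\pi_!$ or $\frac12\pi_!(K\,\cdot\,)$ of
$$
(-1)^{|I|-1}(|I|-1)!\prod_{j\in I}\lambda_j\nu(v_j).
$$
This expression is the part of $\log(1+N)$ that involves exactly the variables $\lambda_j$ with $j\in I$. Summing over the partitions gives~\eqref{eq_gen}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_taut}]
The classes $K$ and $\nu(v_j)$ extend to $\overline{\CC}$. For $K$ we take the first Chern class of the relative dualizing sheaf. For $\nu(v_j)$ we use the same characterization as in Section~\ref{section_prelim}, which applies because $R^1\pi_*\Q$ is constant on $S$.

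The space $S$ retracts onto $B_0\times\{t=0\}$. So the classes $\pi_!(\,\cdot\,)$ in~\eqref{eq_gen} are pulled back to $B$ from $B_0$. Collapsing the vanishing cycles maps a nearby smooth family over $B_0$ to the nodal one, with degree one onto each component. Hence $\pi_!$ can be computed as the sum of the fibre integrals over the $g$ components $A_k\times B_0$ of the nodal family.

Take $(v_1,\ldots,v_g)=(a_e^*,b_2^*,\ldots,b_{g-1}^*,b_e^*)$, and put
$$
y_j=\lambda_js_j,\qquad Y_0=Y_1=0,\qquad Y_k=y_2+\cdots+y_k\quad(2\le k\le g-1).
$$
On the nodal family, the class $\nu(v_j)$ is the pullback of $v_j$ under the map to $A_1\times\cdots\times A_g$ that sends $z\in A_k$ to $(w_1,\ldots,w_{k-1},z,0,\ldots,0)$. Indeed, this pullback restricts to $v_j$ on the fibres and to zero on the section $o$. Thus on $A_k\times B_0$ we have
$$
N=Y_{k-1}+f_k,\qquad
f_k=\begin{cases}\lambda_1a_e^*+\lambda_gb_e^*&\text{if }k=e,\\ \lambda_kb_k^*&\text{if }2\le k\le g-1,\\ 0&\text{otherwise.}\end{cases}
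$$
The restriction of $N$ to the node $n_k$ is $Y_k$.

On $A_k\times B_0$, the class $K$ is dual to the union of the nodal sections, and each node lies on two components. Therefore
\begin{equation}\label{eq_l}
\exp\Bigl(\tfrac12\pi_!\bigl(K\log(1+N)\bigr)\Bigr)=\prod_{k=1}^{g-1}(1+Y_k).
\end{equation}
Since $f_k^2=0$ for $k\ne e$, only the component $A_e$ contributes to $\pi_!\log(1+N)$. Taking the term of $\log(1+Y_{e-1}+f_e)$ that is quadratic in $f_e$, we get
\begin{equation}\label{eq_k}
\pi_!\log(1+N)=\pm\lambda_1\lambda_g\,(1+Y_{e-1})^{-2},
\end{equation}
with the same sign for both values of $e$. The square of~\eqref{eq_k} is zero. By Lemma~\ref{lem_gen}, we conclude that $r_i(v^{(e)})=0$ on $B$ for $i\ge2$.

For $i=1$ we obtain $r_1(v^{(e)})=\pm m_e\,s_2\cdots s_{g-1}$, again with a sign independent of $e$. Here $m_e$ is the coefficient of $y_2\cdots y_{g-1}$ in
$$
(1+Y_{e-1})^{-2}\prod_{k=1}^{g-1}(1+Y_k).
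$$
For $e=1$, the part of degree $g-2$ of this expression is $Y_2Y_3\cdots Y_{g-1}$. The monomial $y_2\cdots y_{g-1}$ occurs in it once, so $m_1=1$. For $e=g$, the expression equals $(1+Y_{g-1})^{-1}\prod_{k=1}^{g-2}(1+Y_k)$. Its part of degree $g-2$ is
$$
\prod_{k=1}^{g-2}(Y_k-Y_{g-1})=(-1)^{g}\prod_{k=1}^{g-2}(y_{k+1}+\cdots+y_{g-1}),
$$
so $m_g=(-1)^g$. Thus $m_1+(-1)^gm_g=2$.
\end{proof}

\section{Proof of Theorems~\ref{thm_main} and~\ref{thm_rep}}\label{section_proof}

\begin{propos}\label{propos_eval}
Let $v$ be the vector~\eqref{eq_v}, and let $c\colon[0,1]\to\T$ be a smooth path starting at $q$. Then
$$
\bigl\langle\Psi(c,v),[B]\bigr\rangle=\begin{cases}\pm2&\text{if }c(1)=q',\\ 0&\text{if }c(1)=q.\end{cases}
$$
\end{propos}

\begin{proof}
Let $X_B\to B$ be the pullback of $X\to\CT$. Let $S^1_c$ be the circle made of two copies of $[0,1]$ glued at their ends. The path $c$ gives a map $X_B\times S^1_c\to\widehat Y$. On $X_B$, the class $d/c$ is the integral of $e(\widehat F)-e(\widehat G)$ over $S^1_c$.

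By Lemma~\ref{lem_theta}, the theta characteristics $q$ and $q'$ have no nonzero sections on the curves parametrized by $B$. By Proposition~\ref{propos_phi}(2), over $X_B\times S^1_c$ we may therefore glue by $\rho$ instead of $\varphi$. Then $\widehat F$ is a complex vector bundle, and its Euler class is $c_g(\widehat F)$. Put
$$
\xi=[\widehat F]-[\widehat G]\in K^0(X_B\times S^1_c).
$$

We claim that $\xi$ is pulled back from $B\times S^1_c$. The bundles $F$ and $G$, and their gluing by $\rho$, make sense for any family of effective divisors of degree at least $g$ in place of $Z$. Suppose that $Z_1\le Z_2$ are two such divisors. Since $H^1(C,L(Z_1))=0$, the map $\rho$ identifies both $F_{Z_2}/F_{Z_1}$ and $G_{Z_2}/G_{Z_1}$ with $H^0\bigl(C,L(Z_2)/L(Z_1)\bigr)$. Hence
$$
\widehat F_{Z_2}/\widehat F_{Z_1}\cong\widehat G_{Z_2}/\widehat G_{Z_1},
$$
and $Z_1$ and $Z_2$ give the same class $\xi$. Applying this to $Z\le Z+go$ and to $go\le Z+go$, we see that $\xi$ may be computed from the divisor $go$. This proves the claim.

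The class $\xi$ is trivial on the second copy of $[0,1]$. So for $i\ge1$ its Chern class $c_i(\xi)$ is the product of a class $\gamma_i\in H^{2i-1}(B)$ with the generator of $H^1(S^1_c)$. The bundle $\widehat G$ is pulled back from $X_B\times[0,1]$, so it is isomorphic to the pullback of $G_q$. From $c(\widehat F)=c(\xi)\,c(\widehat G)$ we obtain
$$
d/c=\pm\sum_{i=1}^g\gamma_i\,c_{g-i}(G_q)\qquad\text{on }X_B .
$$
By~\eqref{eq_Psi} and Proposition~\ref{propos_taut}, it follows that
$$
\bigl\langle\Psi(c,v),[B]\bigr\rangle=\pm\bigl\langle\gamma_1\,r_1(v),[B]\bigr\rangle=\pm2\bigl\langle\gamma_1,[S^1_t]\bigr\rangle .
$$

Up to sign, $\langle\gamma_1,[S^1_t]\rangle$ is the degree of the line bundle $\det\widehat G\otimes(\det\widehat F)^{-1}$ for the divisor $go$ on the torus $S^1_t\times S^1_c$. This line bundle has a section equal to $\det\rho$ on the first copy of $[0,1]$ and to $1$ on the second. By fact~(3) of Section~\ref{section_prelim}, its degree is the intersection number of the annulus $S^1_t\times[0,1]\to\CJ$ with $\Theta$.

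Lift $c$ to $\R^{2g}$. Then $\theta[c(s)](0,\tau)$ is a function on this annulus. By fact~(3) again, the intersection number is, up to sign, the difference of the winding numbers of this function along the two boundary circles. An integral shift of a characteristic multiplies a theta constant by a nonzero constant. So Lemma~\ref{lem_theta} shows that the difference is $1$ if $c(1)=q'$ and $0$ if $c(1)=q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rep}]
We start with the group $\I_g^1$. The vector $v$ lies in a copy of $\bV$ in $\Lambda^gH^*$. Indeed, put $\beta=b_2^*\wedge\cdots\wedge b_{g-1}^*$ and $\omega=\sum_j a_j^*\wedge b_j^*$. If $g$ is odd, then
$$
v=\pm(a_1^*\wedge b_1^*-a_g^*\wedge b_g^*)\wedge\beta
$$
has zero contraction with the symplectic form, so it lies in $\bV_{1^g}$. If $g$ is even, then $v=\omega\wedge\beta$, and $\beta$ lies in $\bV_{1^{g-2}}$.

Let $c$ be a path from $q$ to $q'$, and let $\bar c$ be its component in the summand $\bS$ of~\eqref{eq_split}. The difference $c-\bar c$ is a rational combination of loops based at $q$. By Proposition~\ref{propos_eval}, we get $\langle\Psi(\bar c,v),[B]\rangle=\pm2$. Hence the restriction
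\begin{equation}\label{eq_restr}
\Psi\colon\bS\otimes\bV\longrightarrow H^{g-1}(\I_g^1)
\end{equation}
is nonzero.

The level $2$ subgroup of $\Gamma$ acts trivially on $\bS$. It is Zariski dense in $\mathbf{Sp}_{2g}$, so it acts absolutely irreducibly on $\bV$. Every subrepresentation of $\bS\otimes\bV$ therefore has the form $\bS'\otimes\bV$ for a subrepresentation $\bS'\subseteq\bS$. Thus $\bS\otimes\bV$ is irreducible, and~\eqref{eq_restr} is injective.

Next, note that $\bS\otimes\bV$ is not algebraic. For primitive $x$, the transvection $t_x$ acts on $\CQ$ as a nontrivial involution. So it has the eigenvalue $-1$ on $\bS$. It is unipotent on $\bV$, so it has the eigenvalue $-1$ on $\bS\otimes\bV$.

We now pass to the closed surface $\Sigma_g$. The Birman exact sequence
$$
1\longrightarrow\pi_1(U\Sigma_g)\longrightarrow\I_g^1\longrightarrow\I_g\longrightarrow1,
$$
where $U\Sigma_g$ is the unit tangent bundle, gives a $\Gamma$-equivariant spectral sequence
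$$
E_2^{i,j}=H^i(\I_g)\otimes H^j(U\Sigma_g)\ \Longrightarrow\ H^{i+j}(\I_g^1).
$$
The groups $H^j(U\Sigma_g)$ for $j=0,1,2,3$ are $\Q$, $H^*$, $H^*$, and $\Q$. By Theorem~\ref{thm_Gai}, the terms with $i\le g-2$ are finite-dimensional and algebraic. The kernel and the cokernel of
$$
H^{g-1}(\I_g)\longrightarrow H^{g-1}(\I_g^1)
$$
have finite filtrations by subquotients of such terms. So the image of~\eqref{eq_restr} maps to zero in the cokernel, and its preimage in $H^{g-1}(\I_g)$ is finite-dimensional. Finite-dimensional rational representations of $\Gamma$ are semisimple~\cite[Sect.~16]{BMS67}. Hence this preimage contains a copy of $\bS\otimes\bV$ that injects into $H^{g-1}(\I_g^1)$.

The map $H^{g-1}(\I_g)\to H^{g-1}(\I_g^1)$ factors through $H^{g-1}(\I_{g,1})$, so the same copy injects into $H^{g-1}(\I_{g,1})$. The statement about homology follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
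By Theorem~\ref{thm_rep}, the transvection $t_x$ has the eigenvalue $-1$ on a quotient of $H_{g-1}(\I_{g,p}^b;\Q)$. So no power of $t_x-1$ annihilates this space, or the integral homology group. In particular, the representation is not algebraic.
\end{proof}

\section{Proof of Theorem~\ref{thm_level}}\label{section_level}

Let $\Gamma[\ell]\le\Gamma$ be the level $\ell$ subgroup. By Borel's stability theorem, with the range recorded in~\cite{Tsh19}, the restriction $H^i(\Gamma;V')\to H^i(\Gamma[\ell];V')$ is an isomorphism for every algebraic $V'$ and every $i\le g-2$. Consider the spectral sequence
$$
H^i\bigl(\Gamma[\ell];H^j(\I_g^1)\otimes V\bigr)\ \Longrightarrow\ H^{i+j}(\Mod_g^1[\ell];V).
$$
By Theorem~\ref{thm_Gai}, the finite group $\Gamma/\Gamma[\ell]$ acts trivially on the terms with $i+j\le g-2$. So it acts trivially on $H^k(\Mod_g^1[\ell];V)$ for $k\le g-2$. The invariants of this action form $H^k(\Mod_g^1;V)$, and the first assertion follows.

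For the second assertion, we carry out the construction of Section~\ref{section_class} on the quotient by $\Gamma$. The real subbundle $W^+$ can be chosen on $Y_0/\Gamma$. Thus $d$ is the pullback of a class $\bar d\in H^{2g}(Y/\Gamma,Y_0/\Gamma)$.

The pair $(Y/\Gamma,Y_0/\Gamma)$ fibres over $X/\Gamma$ with fibre $(\T,\CQ)$, and the map $\mu$ acts on it fibrewise. On $H^*(\T,\CQ)$, the eigenspace of $\mu$ with eigenvalue $1$ is the summand $\bS^*$ in degree one. All other eigenvalues are positive powers of $3$. By the Leray spectral sequence, the generalized $1$-eigenspace of $\mu$ on $H^{2g}(Y/\Gamma,Y_0/\Gamma)$ is $H^{2g-1}(X/\Gamma;\bS^*)$. The component of $\bar d$ in this space pulls back on $X$ to the map $c\mapsto d/c$, where $c\in\bS$.

Similarly, the map $\nu$ comes from the unique class in $H^1(\CC/\Gamma;H\otimes\Q)$ that restricts to the identity on the fibres and to zero on the section. Formula~\eqref{eq_Psi} with these twisted classes defines an element of
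$$
H^{g-1}(\Mod_g^1;\bS^*\otimes\bV^*)\cong\Hom_{\Sp_{2g}(\F_2)}\bigl(\bS,H^{g-1}(\Mod_g^1[2];\bV)\bigr).
$$
Its restriction to $\I_g^1$ is the map~\eqref{eq_restr}, so it is nonzero. Hence $H^{g-1}(\Mod_g^1[2];\bV)$ contains the nontrivial representation $\bS$ of $\Sp_{2g}(\F_2)$. The image of $H^{g-1}(\Mod_g^1;\bV)$ consists of invariant classes, so the restriction map is not surjective. \qed

\end{document}
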